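\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

\title{Soliton Resolution for the Schr\"odinger Equation\\ Coupled to a Classical Nucleus}
\author{Claude}
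\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove soliton resolution for the Ehrenfest system in $\R^d$, $d\ge3$, which describes a wave function in a potential well carried by a recoiling classical particle. For a generic Schwartz potential, with any number of bound states, every finite energy solution splits into one moving eigenstate, a free wave and a remainder. The kinetic energy of the remainder in the rest frame of the particle tends to zero. For $d\ge5$ the remainder tends to zero in $H^1$. We assume no smallness, no symmetry and no Fermi Golden Rule. The main step is a rigidity theorem for an explicit dense class of wells: a well that carries a wave without radiating moves with constant velocity.
\end{abstract}

\section{Introduction}

Komech and Kopylova \cite{KK} studied a Schr\"odinger field coupled to a classical particle. They showed that a solution starting near the solitary manifold scatters into a soliton and a free wave. In their model the particle is a source for the field. This paper treats the coupling of quantum mechanics, where the particle acts on the wave function through a potential, and it covers all solutions of finite energy.

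Let $d\ge3$, $M>0$, and let $V$ be a real potential. The wave function $\psi$ and the position $q$ of the particle (the nucleus) obey the Ehrenfest system
\begin{equation}\label{S}
\left\{\begin{aligned}
i\dot\psi(t,x)&=-\tfrac12\Delta\psi(t,x)+V(x-q(t))\psi(t,x),\\
M\ddot q(t)&=\int\nabla V(x-q(t))\,|\psi(t,x)|^2dx,
\end{aligned}\right.\qquad x\in\R^d .
\end{equation}
Its Hamiltonian is
\[
\mathcal H=\frac12\int|\nabla\psi|^2dx+\int V(x-q)|\psi|^2dx+\frac M2|\dot q|^2 .
\]
The system is invariant under translations and phase rotations. Put $H=-\frac12\Delta+V$. Each eigenfunction, $H\phi=E\phi$, generates the solitons
\begin{equation}\label{sol}
\psi=e^{i(v\cdot x-v^2t/2-Et)}\phi(x-vt-a),\qquad q=vt+a,\qquad a,v\in\R^d .
\end{equation}
We prove that for generic $V$ every finite energy solution satisfies
\begin{equation}\label{as0}
\dot q(t)\to v_\pm,\qquad
\psi(t,x)\sim e^{i\gamma(t)}e^{iv_\pm\cdot(x-q(t))}\phi_\pm(x-q(t))+W_0(t)\psi_\pm,\qquad t\to\pm\infty .
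\end{equation}
Here $W_0(t)=e^{it\Delta/2}$, and each of $\phi_\pm$ is a \emph{single} eigenfunction of $H$, or zero. If the nucleus is held fixed, a superposition of eigenstates persists forever. By \eqref{as0}, recoil destroys every such superposition, however heavy the nucleus is.

Asymptotics of this kind are the content of the general conjecture on attractors of generic $G$-invariant Hamiltonian equations \cite{KK20}, here with $G=U(1)\times\R^d$. That conjecture was motivated by Bohr's transitions between stationary states.

The results of \cite{KK,IKV}, which develop the method of Buslaev and Perelman \cite{BP}, are local near solitons. The results on tracer particles in a Bose gas \cite{FGS,EFGSS} and on selection of the ground state \cite{SW} are also perturbative. Attraction to solitons for large data was proved by Komech and Spohn \cite{KS} for a particle coupled to the wave equation, under the Wiener condition. Attraction to stationary orbits for a Klein--Gordon field with a point nonlinearity was proved in \cite{KoKo}. Tao \cite{Ta} constructed compact attractors for nonlinear Schr\"odinger equations in dimension $d\ge5$, without identifying them with solitons. For Ehrenfest systems global existence is known \cite{CL}, but we know of no published large data asymptotics for \eqref{S}.

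Like \cite{KoKo}, we work with omega-limit trajectories. The problem has three new features.

i) There is no Wiener condition, since the source $V\psi$ of the radiation is itself unknown. We show directly that a trajectory which does not radiate is a straight line. A complex Appell transformation turns the absence of radiation into a moment condition on the unit circle. A subharmonicity argument, modelled on Hartogs' theorem on singular sets \cite{Ha}, then continues $q(t)$ to an entire function of linear growth.

ii) The acceleration tends to zero at no known rate. To prove that the velocity converges we use a convexity property of the mass distribution, in the spirit of Graf's construction \cite{Gr}.

iii) The radiation is controlled by the double Duhamel argument of \cite{Ta}. For $d=3,4$ we combine it with nonstationary phase in the rest frame of the particle.

\begin{remark}
For $d=3,4$ the asymptotics \eqref{as0} hold in the norm $\|(\nabla-iv_\pm)\,\cdot\,\|_{L^2}$. In these dimensions we do not prove that the remainder tends to zero in $L^2$: it might retain some charge of zero kinetic energy. We obtain no rates, and the Coulomb potential is not covered. Since the coupling is different, our theorem does not contain that of \cite{KK}.
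\end{remark}

\section{Main Results}

\subsection{Existence of Dynamics}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2$. Let $\cV$ be the Fr\'echet space of real Schwartz functions on $\R^d$. A subset of $\cV$ is \emph{residual} if it contains a dense $G_\delta$ set.

\begin{prop}\label{exist}
Let $V\in\cV$. For any $\psi(0)\in H^1$ and $q(0),\dot q(0)\in\R^d$, the system \eqref{S} has a unique solution $\psi\in C(\R,H^1)$, $q\in C^2(\R,\R^d)$. The charge $\|\psi\|^2$, the energy $\mathcal H$ and the momentum $\mathcal P=M\dot q+\int\Im(\bar\psi\nabla\psi)dx$ are conserved, and
\begin{equation}\label{apr}
\sup_t\big(\|\psi(t)\|_{H^1}+|\dot q(t)|+|\ddot q(t)|\big)<\infty .
\end{equation}
\end{prop}
\begin{proof}
The term $V(\cdot-q)\psi\in H^1$ and the force are Lipschitz on bounded subsets of $H^1\times\R^d$. Hence the Duhamel equation is locally solvable by contraction. The conservation laws follow by differentiation for $H^2$ data, and by approximation in general. Finally, $\mathcal H\ge\frac12\|\nabla\psi\|^2+\frac M2|\dot q|^2-\|V\|_{L^\infty}\|\psi\|^2$. This gives \eqref{apr} and global existence.
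\end{proof}
We call these the \emph{finite energy solutions}.

\subsection{Solitary Manifold and Main Result}

We use the following standard facts for $V\in\cV$ \cite{Ag,RS}. The operator $H$ has no positive eigenvalues, and its eigenfunctions span a finite-dimensional space $\cX\subset H^2$. For $\phi\perp\cX$, the function $W_0(-t)e^{-itH}\phi$ converges in $L^2$ as $t\to\pm\infty$.

\begin{theorem}\label{main}
There is a residual set $\mathcal G\subset\cV$ with the following property. Let $V\in\mathcal G$ and $M>0$. For every finite energy solution of \eqref{S} there are $v_\pm\in\R^d$ and $\psi_\pm\in H^1$ such that, as $t\to\pm\infty$,
\begin{gather}
\ddot q(t)\to0,\qquad \dot q(t)\to v_\pm,\label{asq}\\
\psi(t,x)=e^{iv_\pm\cdot(x-q(t))}\phi(t,x-q(t))+W_0(t)\psi_\pm+r(t,x),\label{asp}\\
\|(\nabla-iv_\pm)r(t)\|\to0,\qquad\text{and}\qquad \|r(t)\|_{H^1}\to0\ \text{ if }d\ge5.\label{asr}
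\end{gather}
Here $\phi(t)=e^{i\gamma(t)}\phi_\pm$ with real $\gamma(t)$, and each of $\phi_\pm$ is an eigenfunction of $H$ or zero.
\end{theorem}

By the Sobolev inequality, $r(t)\to0$ also in $L^p$ for $2<p\le 2d/(d-2)$. The set $\mathcal G$ is described by two conditions, which we now state. The first concerns the linear equation
\begin{equation}\label{L}
i\dot\psi=-\tfrac12\Delta\psi+V(x-q(t))\psi,\qquad\psi\in C(\R,L^2),
\end{equation}
where $V\in L^2\cap L^\infty$ is real and $q:\R\to\R^d$ is a given globally Lipschitz function.

\begin{definition}
i) A solution of \eqref{L} is \emph{nonradiating} if $W_0(-t)\psi(t)\wto0$ weakly in $L^2$, both as $t\to+\infty$ and as $t\to-\infty$.

ii) $V$ is \emph{rigid} if \eqref{L} has no nonzero nonradiating solution unless $q$ is affine.

iii) $V$ is a \emph{multipole potential} if it is a finite sum $\sum_jV_j(|x|)p_j(x)$, where the $p_j$ are real polynomials and the $V_j$ are real, bounded, measurable and compactly supported.
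\end{definition}

\begin{theorem}\label{rigid}
Every multipole potential is rigid. In particular, so is every bounded radial potential with compact support.
\end{theorem}

The second condition concerns the set of bound states that exert no force on the nucleus,
\[
\cD=\Big\{\phi\in\cX:\ \int\nabla V\,|e^{-itH}\phi|^2dx=0\ \text{ for all }t\Big\}.
\]
Since $[\nabla,H]=\nabla V$, eigenfunctions $\phi,\phi'$ with eigenvalues $E,E'$ satisfy
\begin{equation}\label{dip}
\langle\nabla V\phi,\phi'\rangle=(E-E')\langle\nabla\phi,\phi'\rangle .
\end{equation}
So $\cD$ contains all eigenfunctions. The nondegeneracy condition says that no dipole transition is forbidden:
\begin{itemize}
\item[(N)] Zero is not an eigenvalue of $H$, and $\int\nabla V\,\phi\phi'\,dx\ne0$ for any two orthonormal real eigenfunctions $\phi,\phi'$.
\end{itemize}
Under (N) the eigenvalues are simple by \eqref{dip}, and \emph{$\cD$ consists only of the eigenfunctions and zero}. Indeed, let $\phi=\sum c_j\phi_j$ have at least two nonzero terms. The highest frequency in $\int\nabla V|e^{-itH}\phi|^2dx$ comes from a single pair, namely the lowest and the highest occupied levels. Its coefficient is nonzero by (N).

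\begin{theorem}\label{dyn}
Let $V\in\cV$ be rigid and $M>0$. Then every finite energy solution of \eqref{S} satisfies \eqref{asq}--\eqref{asr} with some $\phi(t)\in\cD$. If (N) also holds, one can take $\phi(t)=e^{i\gamma(t)}\phi_\pm$ as in Theorem \ref{main}.
\end{theorem}

\begin{prop}\label{gen}
The rigid potentials satisfying (N) form a residual subset $\mathcal G$ of $\cV$.
\end{prop}

Theorem \ref{main} follows from Theorem \ref{dyn} and Proposition \ref{gen}. By Theorem \ref{rigid}, its conclusion also holds for every smooth multipole potential satisfying the finite-dimensional condition (N).

Some genericity is necessary. Each $\phi\in\cD$ gives the exact solution $q=0$, $\psi=e^{-itH}\phi$, and for even $V$ the set $\cD$ contains all superpositions of even eigenfunctions.

Rigidity also has a linear consequence.

\begin{cor}\label{ion}
Let $V$ be rigid and $q$ Lipschitz. Assume that no sequence $q(t_n+\cdot)-q(t_n)$ with $t_n\to\infty$ converges locally uniformly to a linear function. Then every solution of \eqref{L} satisfies $\int_{|x-q(t)|<\rho}|\psi(t,x)|^2dx\to0$ as $t\to+\infty$, for each $\rho$.
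\end{cor}

The assumption holds for every nonconstant periodic $q$. In the accelerated frame this gives complete ionization for $H+\ddot q(t)\cdot x$, that is, by any nonzero continuous periodic electric field of mean zero. This question is raised in \cite{CCLR}. Weak fields are treated in \cite{Ya}, and a one-dimensional delta well in \cite{CLS}.

We prove Theorem \ref{dyn} in Sections \ref{s3}--\ref{s6}. By time reversal it is enough to consider $t\to+\infty$. Theorem \ref{rigid} is proved in Sections \ref{s7}--\ref{s10}, and Proposition \ref{gen} in Section \ref{s11} and the Appendix.

\section{Omega-Limit Trajectories}\label{s3}

In this section $\psi$ solves \eqref{L}, so that $\|\psi\|=\|\psi(t)\|$ is constant. Put
\[
f(t)=V(\cdot-q(t))\psi(t).
\]
For $g\in L^1\cap L^2$ we have $\frac d{dt}\langle\psi(t),W_0(t)g\rangle=-i\langle f(t),W_0(t)g\rangle$. Also $\|f(t)\|_{L^1}\le\|V\|\,\|\psi\|$ and $\|W_0(t)g\|_{L^\infty}\le|t|^{-d/2}\|g\|_{L^1}$. Hence, if $1\le t\le t'$ or $t'\le t\le-1$,
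\begin{equation}\label{cook}
|\langle\psi(t'),W_0(t')g\rangle-\langle\psi(t),W_0(t)g\rangle|\le2\|V\|\,\|\psi\|\,\|g\|_{L^1}|t|^{-1/2}.
\end{equation}
So the weak limits $\psi_\pm$ of $W_0(-t)\psi(t)$ as $t\to\pm\infty$ exist. Moreover, $\psi$ is nonradiating if and only if, for some $C$ and all $g\in L^1\cap L^2$,
\begin{equation}\label{nr}
|\langle\psi(t),W_0(t)g\rangle|\le C\|g\|_{L^1}|t|^{-1/2},\qquad|t|\ge1 .
\end{equation}
In that case one can take $C=2\|V\|\,\|\psi\|$.

\begin{lemma}\label{weak}
Let $V_n\to V$ in $L^2\cap L^\infty$, and let $q_n\to q$ locally uniformly. If the corresponding solutions of \eqref{L} satisfy $\psi_n(0)\wto\psi(0)$, then $\psi_n(t)\wto\psi(t)$ for every $t$.
\end{lemma}
\begin{proof}
The multiplication operators $V_n(\cdot-q_n(t))$ are uniformly bounded and converge strongly. By the Dyson series, the unitary propagators and their adjoints converge strongly.
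\end{proof}

For a sequence $t_n\to\infty$ put
\[
\psi_n(t,x)=\psi(t_n+t,x+q(t_n)),\qquad q_n(t)=q(t_n+t)-q(t_n).
\]

\begin{lemma}\label{omega}
Along a subsequence, $q_n\to q_*$ locally uniformly, and $\psi_n(t)\to\psi_*(t)$ for every $t$, weakly in $L^2$ and strongly in $L^2_{\rm loc}$. The limit $\psi_*$ is a nonradiating solution of \eqref{L} with trajectory $q_*$.
\end{lemma}
\begin{proof}
The convergence of $q_n$ and the weak convergence follow from the Arzel\`a--Ascoli theorem and Lemma \ref{weak}. By dispersion and density, for every $h\in L^2$ and every $t$,
\begin{equation}\label{disp}
(W_0(t_n+t)h)(\cdot+q(t_n))\to0\quad\text{in }L^2_{\rm loc}.
\end{equation}
Let $B$ be a ball. By Duhamel's formula and \eqref{disp},
\[
1_B\psi_n(t)=o(1)-i\int_0^{t_n+t}1_BW_0(\tau)V(\cdot-q_n(t-\tau))\,\psi_n(t-\tau)\,d\tau .
\]
For $\tau>0$ the operator $1_BW_0(\tau)V(\cdot-a)$ is Hilbert--Schmidt and norm continuous in $a$. Its norm is at most $C(1+\tau)^{-d/2}$. Dominated convergence now gives the strong local convergence.

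Finally, apply \eqref{cook} to $\psi_n$. For $t\ge1$ let $t'\to+\infty$, and for $t\le-1$ take $t'=-t_n$. The term at $t'$ becomes $\langle(W_0(t_n)h)(\cdot+q(t_n)),g\rangle$, with $h=\psi_+$ or $h=\psi(0)$ respectively. It tends to zero by \eqref{disp}. Hence $\psi_*$ satisfies \eqref{nr}.
\end{proof}

Corollary \ref{ion} follows at once: under its assumptions $q_*$ is never affine, so $\psi_*=0$.

\section{Relaxation of the Acceleration}\label{s4}

In Sections \ref{s4}--\ref{s6}, $V\in\cV$ is rigid and $(\psi,q)$ is a finite energy solution of \eqref{S}.

\begin{prop}\label{relax}
We have $\ddot q(t)\to0$ as $t\to\infty$. Every limit in Lemma \ref{omega} has the form
\[
q_*(t)=v_*t,\qquad \psi_*(t,x)=e^{i(v_*\cdot x-v_*^2t/2)}(e^{-itH}\phi)(x-v_*t),\qquad\phi\in\cD,
\]
where $v_*=\lim\dot q(t_n)$.
\end{prop}
\begin{proof}
By Lemma \ref{omega}, $M\ddot q_n(t)$ converges pointwise and boundedly to the continuous function
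\[
a(t)=\int\nabla V(x-q_*(t))|\psi_*(t,x)|^2dx .
\]
Hence $M\ddot q_*=a$ and $\dot q_n(0)\to\dot q_*(0)$. By rigidity, either $\psi_*=0$ or $q_*$ is affine. In both cases $a\equiv0$. Thus $\ddot q(t_n)\to0$ along a subsequence of any sequence $t_n\to\infty$, which proves the first claim.

Now $q_*=v_*t$, and Galilean invariance gives the stated form of $\psi_*$ with some $\phi\in L^2$. It also gives $W_0(-t)e^{-itH}\phi\wto0$. The component of $\phi$ in $\cX$ contributes zero to this weak limit. The component in $\cX^\perp$ contributes a vector of the same norm as itself. Hence $\phi\in\cX$, and $a\equiv0$ means that $\phi\in\cD$.
\end{proof}

\section{Convergence of the Velocity}\label{s5}

\begin{prop}\label{vel}
The limit $v=\lim_{t\to\infty}\dot q(t)$ exists.
\end{prop}

It suffices to treat the component $q_1$. Put $j=\Im(\bar\psi\,\pa_1\psi)$. For a Lipschitz function $a$ on $\R$ with $a(y)-|y|$ bounded, define
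\[
I[a](t)=\int\big(a(x_1)-|x_1|\big)|\psi(t,x)|^2dx+\int_0^t\!\!\int\sgn(x_1)\,j(t',x)\,dx\,dt' .
\]
This is a renormalized version of $\int a(x_1)|\psi|^2dx$, and $\frac d{dt}I[a]=\int a'(x_1)j\,dx$. For $\lambda\in\{\frac12,1\}$ and $\xi\in\R$ put
\[
\Phi_\lambda(t,\xi)=I[\,|\cdot-\,\xi|\,](t)+\lambda M|q_1(t)-\xi| .
\]
By \eqref{apr} this function is globally Lipschitz. Its first term is convex in $\xi$. We show that $\Phi_\lambda$ is almost convex along every line.

\begin{lemma}\label{conv}
Let $\xi_0,c\in\R$, and let $J$ be an interval of length $T\ge1$. On $J$, the function $t\mapsto\Phi_\lambda(t,\xi_0+ct)$ differs from a convex function by at most
\[
C\sqrt T+C(1-\lambda)T^2\sup_J|\ddot q| .
\]
The constant $C$ does not depend on $\xi_0$, $c$ or $J$.
\end{lemma}
\begin{proof}
{\it Step i)} Put $\rho=\sqrt T$ and $a(y)=\rho\,a_1(y/\rho)$, where $a_1$ is smooth and convex, and $a_1(y)=|y|$ for $|y|\ge1$. The function
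\[
F(t,\xi)=I[a(\cdot-\xi)](t)+\lambda M|q_1(t)-\xi|
\]
differs from $\Phi_\lambda$ by $O(\rho)$. Along any line $\xi=\xi(t)$ of slope $c$, the virial identity reads
\[
\frac{d^2}{dt^2}I[a(\cdot-\xi)]=\int\Big(a''|(\pa_1-ic)\psi|^2-\tfrac14a''''|\psi|^2-a'\,\pa_1V(x-q)|\psi|^2\Big)dx,
\]
where the derivatives of $a$ are taken at $x_1-\xi$. For $H^1$ solutions it follows by approximating the data in \eqref{L}.

The first term is nonnegative, and the second is $O(\rho^{-3})$. If $|q_1-\xi|>2\rho$, then $a'(x_1-\xi)=\sgn(q_1-\xi)$ for $|x-q|\le\rho$. By \eqref{S} and the decay of $\nabla V$, the third term then equals $-\sgn(q_1-\xi)M\ddot q_1+O(\rho^{-3})$. Therefore, along such lines and for $t\in J$,
\begin{equation}\label{semi}
\frac{d^2F}{dt^2}\ge-\delta\quad\text{where }|q_1(t)-\xi|>2\rho,\qquad\delta:=C\rho^{-3}+(1-\lambda)M\sup_J|\ddot q| .
\end{equation}

{\it Step ii)} Put $K=\lambda M/(16\rho)$ and consider the sup-convolution
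\[
\Theta(t,\xi)=\max_\eta\big[F(t,\eta)-K(\eta-\xi)^2\big].
\]
Since $F$ is Lipschitz uniformly in $\rho$, the function $\Theta$ is continuous and $0\le\Theta-F\le C/K=O(\rho)$.

A maximizer $\eta$ always satisfies $|\eta-q_1(t)|>2\rho$. Otherwise, take the second difference of the bracket at $\eta$ with step $4\rho$. The term $I$ contributes a nonnegative amount. The term $\lambda M|q_1-\eta|$ contributes at least $4\lambda M\rho$. The quadratic term contributes $-32K\rho^2=-2\lambda M\rho$. The sum is positive, which is impossible at a maximum.

{\it Step iii)} Let $t_J$ be the centre of $J$, and put $\theta(t)=\Theta(t,\xi_0+ct)+\frac\delta2(t-t_J)^2$. Let $t_0$ be an interior point of $J$, with maximizer $\eta_0$. Then
\[
\theta(t)\ge F(t,\eta_0+c(t-t_0))-K(\eta_0-\xi_0-ct_0)^2+\tfrac\delta2(t-t_J)^2,
\]
with equality at $t_0$. By \eqref{semi} and Step ii), the right side is convex near $t_0$. A continuous function that is locally touched from below by a convex function at every point is convex. So $\theta$ is convex, and it differs from $\Phi_\lambda(t,\xi_0+ct)$ by $O(\rho+\delta T^2)$.
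\end{proof}

\begin{proof}[Proof of Proposition \ref{vel}]
{\it Step i)} We first show that $q_1(t)/t$ converges. Put $A(t)=[\Phi_1(t,ct)-\Phi_1(0,0)]/t$. Lemma \ref{conv} gives $A(t)\le A(t')+Ct^{-1/2}$ for $1\le t\le t'\le2t$. Summing over dyadic intervals, we get the same bound for all $t'\ge t$. Since $A$ is bounded, the limit
\begin{equation}\label{gc}
g(c)=\lim_{t\to\infty}\Phi_1(t,ct)/t
\end{equation}
exists. It is convex and globally Lipschitz in $c$.

If $v_1$ is a limit point of $q_1(t)/t$, then $g(c)-M|c-v_1|$ is a limit of convex functions of $c$. So $g'$ jumps by at least $2M$ at $v_1$, and there are only finitely many such points. The set of limit points is connected. Hence $q_1(t)/t$ converges to some $v_1$.

{\it Step ii)} Let $t_n\to\infty$ and $\dot q_1(t_n)\to v_1^*$. Put $\xi_n(t)=q_1(t_n)+v_1(t-t_n)$ and
\[
\varphi_n(t)=\Phi_1(t,\xi_n(t)),\qquad D_n(L)=\frac{\varphi_n(t_n+L)+\varphi_n(t_n-L)-2\varphi_n(t_n)}L .
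\]
Fix $L\ge1$. By Lemma \ref{conv}, $D_n(L)\le D_n(2L)+CL^{-1/2}$. Iterating, we get $D_n(L)\le D_n(L_n)+CL^{-1/2}$, where $L_n=2^kL\in[t_n/4,t_n/2]$. Now $\xi_n(t)-v_1t=o(t_n)$, so \eqref{gc} gives $\varphi_n(t)=g(v_1)t+o(t_n)$ on $[t_n/2,3t_n/2]$. Hence $D_n(L_n)\to0$, and
\[
\limsup_n D_n(L)\le CL^{-1/2}.
\]
On the other hand, $\varphi_n(t)=\Phi_{1/2}(t,\xi_n(t))+\frac M2|q_1(t)-\xi_n(t)|$. We apply Lemma \ref{conv} with $\lambda=\frac12$ to the first term, and use $\ddot q\to0$ in both terms. This gives
\[
\liminf_n D_n(L)\ge M|v_1^*-v_1|-CL^{-1/2}.
\]
Letting $L\to\infty$, we obtain $v_1^*=v_1$.
\end{proof}

\section{Soliton Asymptotics}\label{s6}

We now finish the proof of Theorem \ref{dyn}. By \eqref{apr}, $\psi_+\in H^1$. Put
\[
z(t)=\psi(t)-W_0(t)\psi_+,\qquad\text{so that}\qquad W_0(-t)z(t)\wto0\ \text{ in }H^1 .
\]
Take a sequence $t_n$ as in Lemma \ref{omega}. By \eqref{disp}, $z_n:=z(t_n,\cdot+q(t_n))\wto\psi_*(0)$ in $H^1$.

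\begin{lemma}\label{dd}
Let $m(k)$ be a smooth real function which equals a quadratic polynomial for large $|k|$. If $d\le4$, assume that $m$ vanishes near $k=v$. Put $Q(a,b)=\langle m(-i\nabla)a,b\rangle$. Then $Q(z_n-\psi_*(0),z_n-\psi_*(0))\to0$.
\end{lemma}
\begin{proof}
Suppose first that $m(k)=0$ for $|k-v|\le2\delta$. Choose $T$ with $|\dot q(t)-v|\le\delta$ for $t\ge T$. Duhamel's formula, applied towards the past and towards the future, gives
\[
z(t)=W_0(t)h-i\int_T^tW_0(t-t')f(t')dt'=i\int_t^\infty W_0(t-t'')f(t'')dt'' .
\]
Here $h\in H^1$ is fixed, and the last integral converges weakly in $H^1$. We pair the two expressions and use $Q(W_0(t)h,z(t))\to0$:
\begin{equation}\label{pair}
Q(z(t),z(t))=o(1)-\int_T^t\!\int_t^\infty\Gamma(t',t'')\,dt''dt',\qquad\Gamma=Q\big(W_0(t''-t')f(t'),f(t'')\big).
\end{equation}
Put $F(t,y)=f(t,y+q(t))$, $\tau=t''-t'$ and $a=(q(t'')-q(t'))/\tau$. Then
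\[
\Gamma=e^{i\tau a^2/2}\int m(k)e^{-i\tau|k-a|^2/2}\hat F(t',k)\overline{\hat F(t'',k)}\,dk .
\]
Since $|a-v|\le\delta$, we have $|k-a|\ge c(1+|k|)$ on the support of $m$. We integrate by parts three times with the operator $i\tau^{-1}|k-a|^{-2}(k-a)\cdot\nabla_k$. Each step gains a factor $\tau^{-1}(1+|k|)^{-1}$, so
\[
|\Gamma|\le C\tau^{-3}\|(1+|y|)^3F(t')\|\,\|(1+|y|)^3F(t'')\| .
\]
The integrated expression is also continuous in $a$, and in $F(t'),F(t'')$ with respect to these weighted norms. Moreover $|\Gamma|\le C$ by \eqref{apr}. Thus $|\Gamma|\le C(1+\tau)^{-3}$, which is integrable over the quadrant $t'<t<t''$.

By Lemma \ref{omega} and the decay of $V$, the functions $F(t_n+t)$ converge to their analogues for $(\psi_*,q_*)$ in every polynomially weighted $L^2$ space. By dominated convergence,
\[
Q(z_n,z_n)\to-\int_{-\infty}^0\int_0^\infty\Gamma_*(t',t'')\,dt''dt',
\]
where $\Gamma_*$ is built from $(\psi_*,q_*)$. The solution $\psi_*$ is nonradiating and bounded in $H^1$. So the computation \eqref{pair}, applied to $\psi_*$ with $t=0$ and $T\to-\infty$, shows that this limit equals $Q(\psi_*(0),\psi_*(0))$. Together with $z_n\wto\psi_*(0)$, this proves the claim.

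If $d\ge5$, it remains to treat $m\in C_0^\infty$. Then $|\Gamma|\le C\tau^{-d/2}\|F(t')\|_{L^1}\|F(t'')\|_{L^1}$. The bound $C(1+\tau)^{-d/2}$ is integrable over the quadrant, and the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyn}]
Propositions \ref{relax} and \ref{vel} give \eqref{asq}. Put $u(t,y)=e^{-iv\cdot y}z(t,y+q(t))$. Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n)\wto\phi\in\cD$ in $H^1$.

Apply Lemma \ref{dd} with $0\le m\le|k-v|^2$, where $m=|k-v|^2$ for $|k-v|\ge\delta$ and $m=0$ near $v$. This gives $\limsup\|\nabla(u(t_n)-\phi)\|\le C\delta$ for every $\delta>0$. Hence
\begin{equation}\label{str}
\|\nabla(u(t_n)-\phi)\|\to0 .
\end{equation}
For $d\ge5$ the choice $m=1+|k|^2$ gives convergence in $H^1$.

Let $P$ be the orthogonal projection onto $\cX$, and let $\phi(t)$ be a point of the closed set $\cD$ nearest to $Pu(t)$. Along the subsequences above, $Pu(t_n)\to\phi$, and so $\phi(t_n)\to\phi$ in $\cX$. This proves \eqref{asp} and \eqref{asr}.

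Now assume (N). The quantity
\[
\mathcal H-v\cdot\mathcal P+\tfrac12v^2(\|\psi\|^2+M)=\tfrac12\|(\nabla-iv)\psi\|^2+\int V(x-q)|\psi|^2dx+\tfrac M2|\dot q-v|^2
\]
is conserved. Since $W_0(-t)z(t)\wto0$, and by \eqref{str}, its limit along $t_n$ equals $\frac12\|(\nabla-iv)\psi_+\|^2+\langle H\phi,\phi\rangle$. So $\langle H\phi,\phi\rangle$ takes the same value $E_*$ at all limit points $\phi$ of $Pu(t)$.

Under (N), the set $\{\phi\in\cD:\langle H\phi,\phi\rangle=E_*\}$ is $\{0\}$ if $E_*=0$. Otherwise it is a finite union of disjoint circles $\{e^{i\gamma}\phi_j:\gamma\in\R\}$, one for each eigenvalue. The limit set of the bounded continuous curve $Pu(t)$ is connected. It therefore equals $\{0\}$ or lies in one circle. We take for $\phi(t)$ zero, or the nearest point of that circle.
\end{proof}

\section{Analyticity in the Angular Variable}\label{s7}

In Sections \ref{s7}--\ref{s10} we prove Theorem \ref{rigid}. Let $V$ be a multipole potential supported in $B=\{|y|\le R\}$. Let $|\dot q|\le v_0$, and let $\psi$ be a nonradiating solution of \eqref{L}. We assume that $q$ is not affine, and show that $\psi=0$.

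Choose any orthonormal coordinates, and let $O_\theta$ be the rotation in the $(y_1,y_2)$-plane. For a function $g$ on $B$ put
\[
(\Pi_mg)(y)=\frac1{2\pi}\int_0^{2\pi}g(O_\theta y)e^{-im\theta}d\theta,\qquad m\in\Z .
\]
As before, $F(t,y)=V(y)\psi(t,y+q(t))$. The next lemma is of Combes--Thomas type \cite{CT}. It is the only place where the multipole form of $V$ is used.

\begin{lemma}\label{ang}
For every $N$ there is $C_N$ such that $\|\Pi_mF(t)\|\le C_Ne^{-N|m|}$ for all $t$ and $m$.
\end{lemma}
\begin{proof}
Let $u(t)=1_B\psi(t,\cdot+q(t))$ and $S_\tau=1_BW_0(\tau)1_B$. Since $\psi$ is nonradiating, Duhamel's formula holds from $t=-\infty$. By the explicit kernel of $W_0$,
\begin{equation}\label{vol}
u(t)=-i\int_0^\infty e^{i\tau a^2/2}\,e^{ia\cdot y}S_\tau e^{-ia\cdot y}\,Vu(t-\tau)\,d\tau,\qquad a=\frac{q(t)-q(t-\tau)}\tau .
\end{equation}
Here $|a|\le v_0$. The operator $S_\tau$ is compact, commutes with $\Pi_m$, and has norm at most $C(1+\tau)^{-d/2}$. By dominated convergence,
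\[
\ve_l:=\int_0^\infty\Big\|S_\tau\sum_{|m|>l}\Pi_m\Big\|\,d\tau\to0,\qquad l\to\infty .
\]
Introduce the norms $\|g\|_L^2=\sum_me^{2N\min(|m|,L)}\|\Pi_mg\|^2$. Multiplication by a function $A$ has norm at most $\sum_me^{N|m|}\|\Pi_mA\|_{L^\infty(B)}$ with respect to $\|\cdot\|_L$. For $A=V$ this sum has finitely many terms. For $A=e^{\pm ia\cdot y}$ it is bounded uniformly in $|a|\le v_0$, because $A(O_\theta y)$ is entire in $\theta$.

The number $X_L=\sup_t\|u(t)\|_L$ is finite. Splitting $S_\tau$ in \eqref{vol} into the parts $|m|>l$ and $|m|\le l$, we get
\[
X_L\le C_N\big(\ve_lX_L+e^{Nl}\|\psi\|\big),
\]
with $C_N$ independent of $L$ and $l$. Choose $l$ with $C_N\ve_l\le\frac12$. Then $X_L$, and hence $\sup_t\|Vu(t)\|_L$, is bounded uniformly in $L$.
\end{proof}

\section{Moment Condition on the Circle}\label{s8}

Put
\[
s=s(t)=\frac1{t+i},\qquad\zeta=\zeta(t)=2is-1=\frac{i-t}{i+t},
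\]
and fix a continuous branch of $s^{1/2}$. The map $\zeta$ sends the upper half-plane onto the unit disc, and $\R$ onto $\T\setminus\{-1\}$, where $\T$ is the unit circle.

Let $\Xi(\zeta,Y)$ be smooth in $\zeta\in\T$ and entire in $Y\in\C^d$. A direct computation gives the following complex Appell transformation, valid in any dimension:
\begin{equation}\label{app}
U=s^{d/2}e^{-isx^2/2}\,\Xi(\zeta,sx)\ \text{ solves }\ i\pa_tU=\tfrac12\Delta U\quad\text{if}\quad\pa_\zeta\Xi=\tfrac14\Delta_Y\Xi .
\end{equation}
With $f=V(\cdot-q)\psi$, define
\[
\Lambda(\Xi)=\iint f(t,x)\,s^{d/2}e^{-isx^2/2}\,\Xi(\zeta(t),s(t)x)\,dx\,dt .
\]
We have $|e^{-isx^2/2}|\le1$, and $|s|^{d/2}$ is integrable. Also $|sx|$ is bounded on the support of $f$. So $\Lambda$ is a finite measure with compact support in $\T\times\C^d$.

For $k\in\C^d$, the function $U_k=s^{d/2}e^{-is(x-k)^2/2}$ is the complex conjugate of a free wave with Schwartz data. Here $(x-k)^2$ is the bilinear square. Hence $\frac d{dt}\int\psi U_k\,dx=-i\int fU_k\,dx$. Since $\psi$ is nonradiating, $\iint fU_k\,dx\,dt=0$. With $\beta=ik$ this reads
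\begin{equation}\label{mom}
\Lambda\big(e^{\beta\cdot Y+\zeta\beta^2/4}\big)=0,\qquad\beta\in\C^d .
\end{equation}

Write $Y=(Y_1,Y_2,Y'')$, and put $w=Y_1+iY_2$, $\tilde w=Y_1-iY_2$. Let $|w|,|\tilde w|\le A$ on the support of $\Lambda$. Fix $\beta''\in\C^{d-2}$. For functions $\Xi(\zeta,w,\tilde w)$ put
\[
\Lambda'(\Xi)=\Lambda\big(e^{\beta''\cdot Y''+\zeta\beta''^2/4}\,\Xi\big).
\]
By \eqref{mom}, $\Lambda'(e^{\alpha w+\alpha'\tilde w+\alpha\alpha'\zeta})=0$ for all $\alpha,\alpha'\in\C$. Let $\alpha\ne0$, and differentiate in $\alpha'$ at $\alpha'=0$. We obtain
\begin{equation}\label{bat}
\Lambda'\big(e^{\alpha w}h(\xi)\big)=0,\qquad\xi:=\zeta+\tilde w/\alpha,
\end{equation}
for all polynomials $h$, and hence for all entire $h$. These test functions are analogues of Bateman's undistorted waves \cite{Ba}.

Consider the Cauchy transform
\[
G(\sigma,\alpha)=\Lambda'\Big(\frac{e^{\alpha w}}{\xi-\sigma}\Big).
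\]
It is holomorphic in the connected domain $\Omega=\{(\sigma,\alpha):|\sigma|+A/|\alpha|<1\}$. Applying \eqref{bat} to $(h(\xi)-h(\sigma))/(\xi-\sigma)$, we find that for entire $h$
\begin{equation}\label{mult}
h(\sigma)\,G(\sigma,\alpha)=\Lambda'\Big(\frac{e^{\alpha w}h(\xi)}{\xi-\sigma}\Big).
\end{equation}

We regard $s(t)q(t)$ as a function of $\zeta\in\T\setminus\{-1\}$. It is bounded and continuous there. Let $\mathbf b(\sigma)\in\C^d$ be its Poisson integral, and put $b=\mathbf b_1+i\mathbf b_2$. The next lemma says that the growth of $G$ is governed by the trajectory alone, and not by the size of the well.

\begin{lemma}\label{type}
For any $r<1$ and $\ve>0$ there are $C$ and $\alpha_0$ such that
\[
|G(\sigma,\alpha)|\le Ce^{\Re(\alpha b(\sigma))+\ve|\alpha|},\qquad|\sigma|\le r,\quad|\alpha|\ge\alpha_0 .
\]
\end{lemma}
\begin{proof}
{\it Step i)} The function $p=s\,(q_1+iq_2)$ on $\T$ is bounded and has at most one discontinuity. So there are trigonometric polynomials $p_0$ and $p_1$, with $p_1$ real, such that $|p-p_0|\le p_1$ and the mean of $p_1$ is as small as we wish. We choose them so that the Poisson integral of $p_1$ is at most $\ve/4$ for $|\sigma|\le r$.

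Let $\ell_\alpha$ be the polynomial with $\Re\ell_\alpha=\Re(\alpha p_0)+|\alpha|p_1$ on $\T$ and $\Im\ell_\alpha(0)=0$. Its degree is bounded, and its coefficients are $O(|\alpha|)$. Moreover,
\begin{equation}\label{ell}
\Re\ell_\alpha\ge\Re(\alpha p)\ \text{ on }\T\setminus\{-1\},\qquad\Re\ell_\alpha(\sigma)\le\Re(\alpha b(\sigma))+\tfrac\ve2|\alpha|\ \text{ for }|\sigma|\le r .
\end{equation}
By \eqref{mult} with $h=e^{-\ell_\alpha}$,
\begin{equation}\label{GF}
e^{-\ell_\alpha(\sigma)}G(\sigma,\alpha)=\int s^{d/2}\int_BF(t,y)\,Z(t,y)\,dy\,dt,
\end{equation}
where, with $x=q(t)+y$ and $Y=sx$,
\[
Z=e^{-isx^2/2+\beta''\cdot Y''+\zeta\beta''^2/4}\ \frac{e^{\alpha w-\ell_\alpha(\xi)}}{\xi-\sigma}.
\]

{\it Step ii)} Choose $N$ with $e^{-N}R\le\ve/2$, and let $y$ be \emph{complex} with $|y|\le e^NR$. The first factor of $Z$ is bounded uniformly in $t$, because $|s|\le1$, $|sq|\le C$ and $\Re(-isq^2)\le0$. Also $|\xi-\zeta|\le C/|\alpha|$. So for large $|\alpha|$ we have $|\xi-\sigma|\ge(1-r)/2$ and $|\ell_\alpha(\xi)-\ell_\alpha(\zeta)|\le C$. Finally, $w=p+s(y_1+iy_2)$. By \eqref{ell}, $Z$ is holomorphic in $y$ and
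\[
|Z(t,y)|\le Ce^{|\alpha||y_1+iy_2|}.
\]

{\it Step iii)} Let $y\in B$. The rotation $O_\theta$ multiplies $y_1+iy_2$ by $e^{i\theta}$, also for complex $\theta$. For $0\le\Im\theta\le N$ we have $|O_\theta y|\le e^NR$. We move the contour in the definition of $\Pi_m$ to $\Im\theta=N$, and obtain
\[
|\Pi_mZ(t,y)|\le Ce^{N|m|}e^{|\alpha|e^{-N}R}\le Ce^{N|m|}e^{\ve|\alpha|/2}.
\]
By Lemma \ref{ang} with $N+1$ in place of $N$,
\[
\Big|\int_BFZ\,dy\Big|=\Big|\sum_m\int_B\Pi_{-m}F\;\Pi_mZ\,dy\Big|\le Ce^{\ve|\alpha|/2}.
\]
The lemma now follows from \eqref{GF} and \eqref{ell}.
\end{proof}

\section{Analyticity in the Disc}\label{s9}

\begin{lemma}\label{hart}
If $b$ is not holomorphic, then $G\equiv0$.
\end{lemma}
\begin{proof}
The set where $\bar\pa b\ne0$ is open and nonempty. Fix $\sigma$ in this set, and fix $\delta\in(0,\frac12)$ with $|\sigma|+\delta<1$. Let $|\omega|=1$. For large $|\alpha|$, the function
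\[
\tau\mapsto\log|G(\sigma+\tau,\alpha(1+\omega\tau))|
\]
is subharmonic near the disc $|\tau|\le\delta$. Since $b$ is harmonic, the means of $b(\sigma+\tau)$ and $\tau\,b(\sigma+\tau)$ over $|\tau|=\delta$ are $b(\sigma)$ and $\delta^2\bar\pa b(\sigma)$. By Lemma \ref{type},
\[
\log|G(\sigma,\alpha)|\le\Re(\alpha b(\sigma))+\delta^2\Re\big(\alpha\omega\,\bar\pa b(\sigma)\big)+2\ve|\alpha|+C,
\]
uniformly in $\omega$. Choose $\omega$ so that $\alpha\omega\,\bar\pa b(\sigma)$ is negative, and take $\ve=\delta^2|\bar\pa b(\sigma)|/4$. Then
\[
|e^{-\alpha b(\sigma)}G(\sigma,\alpha)|\le Ce^{-2\ve|\alpha|}
\]
for all large complex $\alpha$. The function inside the modulus is holomorphic in $\alpha$ near infinity, so it vanishes identically. Thus $G=0$ on an open subset of $\Omega$, and hence on all of $\Omega$.
\end{proof}

The vector function $\mathbf b$ is not holomorphic. Otherwise $(t+i)\mathbf b(\zeta(t))$ would be holomorphic in the upper half-plane, of at most linear growth, and continuous up to $\R$ with the real boundary values $q(t)$. By Schwarz reflection and Liouville's theorem, $q$ would be affine.

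So $\bar\pa\mathbf b(\sigma_0)\ne0$ for some $\sigma_0$. Call an orthonormal frame $(e_1,\dots,e_d)$ \emph{good} if
\[
(e_1\pm ie_2)\cdot\bar\pa\mathbf b(\sigma_0)\ne0\qquad\text{for both signs}.
\]
The vectors $e_1+ie_2$ span $\C^d$ as the frame runs over $SO(d)$. So each of the two conditions fails only on a proper analytic subset of $SO(d)$. Hence the good frames form an open dense set.

\begin{lemma}\label{all}
In a good frame, $\Lambda'(\Xi)=0$ for every $\beta''$ and every solution of $\pa_\zeta\Xi=\pa_w\pa_{\tilde w}\Xi$ that is holomorphic in $(\C\setminus\{0\})\times\C^2$.
\end{lemma}
\begin{proof}
By Lemma \ref{hart}, all $\sigma$-derivatives of $G$ vanish at $\sigma=0$. So for $|\alpha|>2A$, the identity \eqref{bat} holds also for negative powers $h(\xi)=\xi^{-l}$. It therefore holds for every $h$ holomorphic in $\C\setminus\{0\}$. Expand $e^{\alpha w}h(\zeta+\tilde w/\alpha)$ in a Laurent series in $\alpha$. The coefficient of $\alpha^l$, $l\ge0$, gives
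\begin{equation}\label{mode}
\Lambda'\Big(\sum_{j\ge0}\frac{w^{l+j}\tilde w^j}{(l+j)!\,j!}\,h^{(j)}(\zeta)\Big)=0 .
\end{equation}
The same argument with $-e_2$ in place of $e_2$ gives \eqref{mode} with $w$ and $\tilde w$ exchanged.

Now write $\Xi=\sum c_{kj}(\zeta)w^k\tilde w^j/(k!\,j!)$. The equation says that $c_{k+1,j+1}=c_{kj}'$. Grouping the terms by the value of $k-j$, we represent $\Xi$ as a sum of functions of the two types above. The sum converges uniformly on compact sets.
\end{proof}

\section{Vanishing Outside a Tube}\label{s10}

Fix a good frame and write $x=(x_1,x')$. For $k'\in\R^{d-1}$ put
\[
g(t,x')=s^{(d-1)/2}e^{-is(x'-k')^2/2},\qquad\psi^\sharp=\int\psi g\,dx',\qquad f^\sharp=\int fg\,dx' .
\]
The function $\bar g$ is a free wave in $\R^{d-1}$. Hence $\psi^\sharp$ and $f^\sharp$ are bounded functions of $t$ with values in $L^2(\R)$, and
\[
i\pa_t\psi^\sharp+\tfrac12\pa_1^2\psi^\sharp=f^\sharp .
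\]
The source $f^\sharp$ is supported in $|x_1-q_1(t)|\le R$. Also $W_0(-t)\psi^\sharp(t)\wto0$ as $t\to\pm\infty$, where $W_0$ now denotes the one-dimensional group.

Let $\chi\in C_0^\infty(\R)$ be of Gevrey class $3/2$, that is, $|\chi^{(j)}|\le C^{j+1}j!^{3/2}$. For $\nu=0,1$ consider the classical power series solutions of $i\pa_tT=\frac12\pa_1^2T$,
\[
T_\nu(t,x_1)=\sum_{j\ge0}\frac{x_1^{2j+\nu}}{(2j+\nu)!}(2i\pa_t)^j\chi(t).
\]

\begin{lemma}\label{loc}
We have $\iint f^\sharp\,T_\nu\,dx_1dt=0$ for $\nu=0,1$.
\end{lemma}
\begin{proof}
For a function $h$ on $\T$ put
\[
\Xi_h(\zeta,Y_1)=\sum_{j\ge0}\frac{Y_1^{2j+\nu}}{(2j+\nu)!}(4\pa_\zeta)^jh(\zeta),\qquad\text{so that}\quad\pa_\zeta\Xi_h=\tfrac14\pa_{Y_1}^2\Xi_h .
\]
If $h=\zeta^l$ with $l\in\Z$, then $\Xi_h$ is holomorphic for $\zeta\ne0$. Lemma \ref{all} applies to $e^{\beta_2Y_2+\zeta\beta_2^2/4}\,\Xi_h$. With $(\beta_2,\beta'')=ik'$ it gives
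\begin{equation}\label{oneD}
\iint f^\sharp\,s^{1/2}e^{-isx_1^2/2}\,\Xi_h(\zeta,sx_1)\,dx_1dt=0 .
\end{equation}
On $\T$ we have $|\pa_\zeta^j\zeta^l|\le(|l|+j)^j$. So for $h=\zeta^l$ and bounded $Y_1$, the series $\Xi_h$ converges absolutely and is $O(e^{C\sqrt{|l|}})$. A function of Gevrey class $3/2$ on $\T$ has Fourier coefficients $O(e^{-c|l|^{2/3}})$. Hence \eqref{oneD} holds for all such functions $h$.

Take $h(\zeta(t))=s^{-1/2-\nu}\chi(t)$, which vanishes near $\zeta=-1$. By \eqref{app}, the test function in \eqref{oneD} is a power series in $x_1$ that solves $i\pa_tT=\frac12\pa_1^2T$. It has the same Cauchy data at $x_1=0$ as $T_\nu$. The equation determines all the other coefficients, so the test function equals $T_\nu$.
\end{proof}

\begin{lemma}\label{slab}
For every $t$, the function $\psi(t)$ is supported in the slab $|x_1-q_1(t)|\le R_1$, where $R_1=R+v_0$.
\end{lemma}
\begin{proof}
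Let $\chi$ be supported in $[-1,1]$. Put $\psi_\chi(t)=\int\chi(t'-t)\psi^\sharp(t')dt'$, and define $f_\chi$ in the same way. Then
\[
\pa_1^2\psi_\chi=-2i\pa_t\psi_\chi+2f_\chi,\qquad\|\pa_t^jf_\chi(t)\|_{L^1}\le C^{j+1}j!^{3/2},
\]
and $f_\chi$ is supported in the strip $|x_1-q_1(t)|\le R_1$. The convergent series
\[
\eta(t,x_1)=2\sum_{j\ge0}\int_{-\infty}^{x_1}\frac{(x_1-y)^{2j+1}}{(2j+1)!}(-2i\pa_t)^jf_\chi(t,y)\,dy
\]
solves the same equation as $\psi_\chi$. It vanishes to the left of the strip, and it is uniformly bounded in the strip.

To the right of the strip, $\eta$ coincides with the function $\eta_\infty$ obtained by integrating over all $y\in\R$. This is a power series in $x_1$ that solves the homogeneous equation. Its Cauchy data at $x_1=0$ are
\[
\eta_\infty(t,0)=-2\iint f^\sharp T_1,\qquad\pa_1\eta_\infty(t,0)=2\iint f^\sharp T_0,
\]
where $T_\nu$ is built from $\chi(\cdot-t)$. They vanish by Lemma \ref{loc}. Hence $\eta_\infty=0$, and $\eta$ is supported in the strip.

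So $\psi_\chi-\eta$ is a free solution that is bounded in $L^2(\R)$. It equals $W_0(t)h$ for some $h\in L^2(\R)$. As $t\to\infty$ we have $W_0(-t)\psi_\chi(t)\wto0$. Also $W_0(-t)\eta(t)\wto0$, by dispersion, since $\eta(t)$ is bounded in $L^1\cap L^2$. Thus $h=0$, and $\psi_\chi=\eta$ is supported in the strip.

Letting $\chi$ tend to the delta function, we find that $\psi^\sharp$ is supported in the strip. Finally, for each $t$ the Gaussians $g(t,\cdot)$ with $k'\in\R^{d-1}$ span a dense subspace of $L^2(\R^{d-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
The first vectors of the good frames contain a basis of $\R^d$. By Lemma \ref{slab}, $\psi(t)$ has compact support for every $t$.

We now use the following case of \cite[Theorem 1]{EKPV}. Let $u\in C([0,1],L^2)$ solve $\pa_tu=i(\Delta u+U(t,x)u)$, where $U$ is bounded and $\int_0^1\|U(t)\|_{L^\infty(|x|>\rho)}dt\to0$ as $\rho\to\infty$. If $e^{a|x|^2}u(0)$ and $e^{a|x|^2}u(1)$ belong to $L^2$ for all $a>0$, then $u=0$. Applying this to $u(t)=\psi(2t)$, we obtain $\psi=0$.
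\end{proof}

\section{Generic Potentials}\label{s11}

Here we prove Proposition \ref{gen}. Let $\{g_j\}$ be a dense sequence in $L^2$. For $l,j\ge1$, let $\mathcal B_{lj}$ be the set of $V\in\cV$ for which \eqref{L} has a nonradiating solution with
\[
q(0)=0,\quad|\dot q|\le l,\quad\max_{|t|\le l}|q(t)-tq(1)|\ge1/l,\quad\|\psi\|\le1,\quad|\langle\psi(0),g_j\rangle|\ge1/l .
\]
Every potential in $\cV$ that is not rigid lies in some $\mathcal B_{lj}$.

Each $\mathcal B_{lj}$ is closed. Indeed, let $V_n\to V$ with $V_n\in\mathcal B_{lj}$. Along a subsequence, the trajectories converge locally uniformly and the initial data converge weakly. By Lemma \ref{weak}, the five conditions above and the estimate \eqref{nr} pass to the limit.

The potentials $\chi(|x|)p(x)$, with a smooth radial cutoff $\chi$ and a polynomial $p$, are dense in $\cV$. This follows from the Weierstrass approximation theorem in $C^k$ on balls. By Theorem \ref{rigid}, none of them lies in $\mathcal B_{lj}$. So each $\mathcal B_{lj}$ is nowhere dense, and the rigid potentials form a residual set. In the Appendix we show that (N) also holds on a residual set. This proves Proposition \ref{gen}, and with it Theorem \ref{main}. \qed

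\section{Appendix}

\subsection*{A. The zero eigenvalue}

The operator $K_V=(-\Delta)^{-1/2}V(-\Delta)^{-1/2}$ is compact and self-adjoint, and it depends norm continuously on $V\in\cV$. If zero is an eigenvalue of $H$, then $-\frac12$ is an eigenvalue of $K_V$. The set of $V$ with the latter property is closed. It meets each line $\R V$ in a countable set. Hence it is nowhere dense.

\subsection*{B. The dipole matrix elements}

Fix $c>0$. It suffices to show that every nonempty open set $\mathcal U\subset\cV$ contains a nonempty open subset on which the second part of (N) holds for all eigenvalues below $-c$. Decreasing $c$ and shrinking $\mathcal U$, we may assume that $-c$ is not an eigenvalue for any $V\in\mathcal U$, and that the total multiplicity below $-c$ is constant.

{\it Step i)} We make the eigenvalues simple by the usual argument (compare \cite{Uh}). Choose $V\in\mathcal U$ with the largest number of distinct eigenvalues below $-c$. Suppose that one of them has two orthonormal real eigenfunctions $\phi,\phi'$. The functions $\phi\phi'$ and $\phi^2-\phi'^2$ cannot both vanish identically. So for some real $W\in C_0^\infty$, the compression of $W$ to the eigenspace is not scalar. Then $V+\ve W$ has more distinct eigenvalues below $-c$ for small $\ve\ne0$, a contradiction.

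After shrinking $\mathcal U$, we may therefore assume that the eigenvalues $E_j<-c$ are simple. Their real normalized eigenfunctions $\phi_j$ depend smoothly on $V$.

{\it Step ii)} Let $E_j<E_k$ and $D(V)=\int\pa_1V\,\phi_j\phi_k\,dx$. There are finitely many such pairs, and $D$ is continuous. So it remains to show that $D$ does not vanish on any nonempty open set.

Suppose that it does, and take $V\in C_0^\infty$ in that set. Let $R_j$ be the reduced resolvent of $H$ at $E_j$. The derivative of $\phi_j$ in the direction $W$ is $-R_j(W\phi_j)$. Since the derivative of $D$ vanishes for all $W\in C_0^\infty$,
\begin{equation}\label{var}
\pa_1(\phi_j\phi_k)+\phi_jA_j+\phi_kA_k=0,\qquad A_j=R_j(\phi_k\pa_1V),\quad A_k=R_k(\phi_j\pa_1V).
\end{equation}
Because $D(V)=0$, we have $(H-E_j)A_j=\phi_k\pa_1V$, and similarly for $A_k$. Put $\kappa_j=\sqrt{-2E_j}$. Then $\phi_j$ and $A_j$ are $L^2$ solutions of equations $(\kappa_j^2-\Delta)u=g$ with $g\in C_0^\infty$.

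By the asymptotics of the fundamental solution, such a function satisfies
\[
u(r\omega)=r^{-\frac{d-1}2}e^{-\kappa_jr}\big(a_u(\omega)+o(1)\big),\qquad\nabla u(r\omega)=-\kappa_j\,\omega\,r^{-\frac{d-1}2}e^{-\kappa_jr}\big(a_u(\omega)+o(1)\big)
\]
as $r\to\infty$, uniformly in $|\omega|=1$. The amplitude $a_u(\omega)=C\int e^{\kappa_j\omega\cdot y}g(y)dy$ is real analytic. If $a_u\equiv0$, the expansion in spherical harmonics shows that $u=0$ outside a ball. By unique continuation, $a_{\phi_j}\not\equiv0$. The same statements hold with the index $k$.

Since $\kappa_k<\kappa_j$, the leading term in \eqref{var} has order $e^{-2\kappa_kr}$. It gives $a_{\phi_k}a_{A_k}\equiv0$. Hence $a_{A_k}\equiv0$, and $A_k=0$ outside a ball. The next term has order $e^{-(\kappa_j+\kappa_k)r}$. It gives $\omega_1a_{\phi_j}a_{\phi_k}\equiv0$, which is impossible for nonzero real analytic functions. \qed

\end{document}
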